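\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\kk{\Bbbk}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\bA{\mathbf{A}}
\def\bK{\mathbf{K}}
\def\ot{^{\otimes t}}

\title{When does one system of linear equations control another?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A system of linear maps defines a seminorm, which measures the largest contribution that a function can make, in a given position, to a count of the associated configurations. The true complexity problem of Gowers and Wolf asks which uniformity norms bound this seminorm from above. We classify the seminorms themselves. For any two systems of finite complexity, we show that one seminorm controls the other if and only if certain explicit spaces of multilinear forms are nested, and that control always holds with polynomial bounds. The bounds are uniform over all finite Abelian groups whose order has no small prime factor.

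It follows that the seminorm of any system of pairwise independent linear forms is polynomially equivalent to a uniformity norm, so the sharp generalized von Neumann theorem has a polynomial converse. In higher dimensions there are further possibilities. For instance, four-point patterns in a number field are classified by the subfield that their cross-ratio generates. The polynomial bounds are proved without any inverse theorem for the uniformity norms.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite Abelian group of odd order and let $f:G\to\C$ be \emph{bounded}, by which we shall always mean that $|f|\le1$. Suppose we wish to know whether $f$ can have a noticeable effect on a count of three-term progressions, that is, whether there are bounded functions $g$ and $h$ for which
\[\E_{x,d}\,f(x)g(x+d)h(x+2d)\]
is not small. Fourier analysis gives a complete answer. The modulus of this average is at most that of the largest Fourier coefficient of $f$, and equality is attained when $g$ and $h$ are suitable characters. Exactly the same is true for the configuration $(x,y,x+y)$. Thus the two patterns are sensitive to the same functions, namely those with large $U^2$-norm.

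For a general system $\cL=(L_0,\dots,L_m)$ of linear maps, the corresponding quantity is
\[\|f\|_\cL=\sup\Bigl|\E_v\,f(L_0v)\prod_{i=1}^mf_i(L_iv)\Bigr|,\]
where the supremum is over bounded $f_1,\dots,f_m$. Let us say that a system $\cM$ \emph{controls} $\cL$ if $\|f\|_\cL$ is small whenever $f$ is bounded and $\|f\|_\cM$ is sufficiently small. The purpose of this paper is to decide when that happens, and with what bounds.

Earlier work has concentrated on control by a uniformity norm. Gowers \cite{G} showed that the $U^{k-1}$-norm controls progressions of length $k$, and Green and Tao \cite{GTprimes} extended his argument to arbitrary systems of pairwise independent linear forms. Gowers and Wolf \cite{GW1} then discovered that the degree supplied by this argument need not be optimal. They conjectured that the $U^{s+1}$-norm suffices precisely when the powers $L_i^{s+1}$ are linearly independent. Their conjecture was proved for $\F_p^n$ in \cite{GW2,HL,HHL} and for cyclic groups in \cite{GTreg,Al}, by means of inverse theorems for the uniformity norms. Manners \cite{Ma1,Ma2} later obtained polynomial bounds, by a very elaborate use of the Cauchy--Schwarz inequality. He also raised a much broader question \cite[Sections 1.1 and 7]{Ma2}: when does an implication between the exact solutions of two linear functional equations yield a polynomial inequality between the corresponding averages?

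These results leave two gaps in our knowledge of $\|\cdot\|_\cL$. The first is that they give upper bounds. The degree is shown to be optimal by exhibiting one function on which the smaller norms fail. That does not tell us whether \emph{every} function with large $U^{s+1}$-norm is detected by the pattern. For progressions this follows from a change of variables. In $\F_p^n$ it can be deduced from the inverse theorem, with polynomial bounds when $s\le3$ \cite{GGMT,GP} and quasipolynomial ones in general \cite{Mi}. We know of no earlier polynomial bound for general systems, even for $s=2$ in a cyclic group.

The second gap appears when the coefficients are matrices, for then $\|\cdot\|_\cL$ need not be equivalent to any uniformity norm. (The subtlety of four-point matrix patterns is already visible in work of Berger, Sah, Sawhney and Tidor \cite{BSST} on popular differences.) Consider the patterns $(x+a_0d,\dots,x+a_3d)$, where the $a_j$ are distinct Gaussian integers acting on $G^2$. We shall see that if the $a_j$ lie on a circle or a line, as the vertices of a square do, then the seminorm is equivalent to the $U^3$-norm. All the other patterns, such as the one given by $0,1,2,i$, are equivalent to one another, and they lie strictly between $U^2$ and $U^3$.

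Our main result, Theorem \ref{main}, closes both gaps. For each $t$ we define a space $P_t(\cL)$ of $t$-linear forms, which can be computed by linear algebra. We prove that for systems of finite complexity, and away from small primes,
\[\cM\text{ controls }\cL\quad\Longleftrightarrow\quad P_t(\cL)\subseteq P_t(\cM)\text{ for every }t,\]
and that the control is then polynomial. The inclusions say that polynomial solutions of one functional equation give polynomial solutions of the other, so this answers Manners's question for such systems, when one function is kept track of. For linear forms we find that $\|\cdot\|_\cL$ is polynomially equivalent to $\|\cdot\|_{U^{s+1}}$, where $s$ is the largest integer such that $L_0^s$ is a linear combination of the other $L_i^s$. One half of this equivalence is the converse discussed above. The other half contains, for large primes, the inequality of Manners's theorem and the asymmetric strengthening conjectured in \cite{Ma2}.

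The main difficulty is that a lower bound for $\|f\|_\cM$ requires us to construct functions to put in the other positions of $\cM$. They would normally be supplied by an inverse theorem, which we cannot afford. Instead we use only the first step of Gowers's approach \cite{G}, which produces a Freiman multi-homomorphism on a dense set at polynomial cost. We never determine the structure of this map, as is done in \cite{GM,Mi}. We show that after a further restriction it obeys every identity of multilinear algebra, up to terms of lower order. That is enough to build an approximate solution of both systems at once, with the same top-order behaviour as a given approximate solution of $\cL$. Dividing one solution by the other lowers the degree, and we repeat the process.

\section{Pattern seminorms and multilinear relations}

Throughout the paper $\kk$ is either $\Q$ or $\F_p$, and vector spaces are finite-dimensional spaces over $\kk$ with a chosen basis. If $X=\kk^d$, then we write $X_G$ for $G^d$. When $\kk=\F_p$, the \emph{admissible} groups $G$ are the groups $\F_p^n$. When $\kk=\Q$, they are the finite Abelian groups of order coprime to some integer $N$. Each of our arguments involves finitely many linear maps, determined by the systems under discussion and including right inverses for the surjective ones. We take $N$ to be a multiple of all their denominators, so that they act on the groups $X_G$ and satisfy the same identities there.

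\begin{definition}
A \emph{system} on $X$ is a sequence $\cL=(L_0,\dots,L_m)$ of surjective linear maps $L_i:V\to X_i$, with $m\ge1$ and $X_0=X$. It has \emph{finite complexity} if $(L_i,L_j):V\to X_i\oplus X_j$ is surjective whenever $i\ne j$. We write
\[\Lambda_\cL(f_0,\dots,f_m)=\E_{v\in V_G}\prod_{i=0}^mf_i(L_iv),\]
and $\|f\|_\cL$ is the maximum of $|\Lambda_\cL(f,f_1,\dots,f_m)|$ over bounded $f_1,\dots,f_m$.
\end{definition}

For linear forms, finite complexity has its usual meaning that no two forms are proportional.

\begin{definition}
A \emph{relation of degree $t$} for $\cL$ is a sequence of $t$-linear forms $B_i:X_i^t\to\kk$ such that
\[\sum_{i=0}^mB_i(L_iv_1,\dots,L_iv_t)=0\]
for all $v_1,\dots,v_t\in V$. We write $P_t(\cL)$ for the space of forms $B_0$ that occur in such relations.
\end{definition}

The forms $B_i$ are not required to be symmetric. If the $L_i$ are linear forms, then $P_t(\cL)$ is one-dimensional when $L_0\ot$ is in the span of the other $L_i\ot$, and zero otherwise.

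Let us make two observations. First, by fixing $v_t$ in a relation we see that fixing the last argument of a form in $P_t(\cL)$ gives a form in $P_{t-1}(\cL)$. Secondly, if $\cL$ has finite complexity and $t\ge m$, then $P_t(\cL)=0$. Indeed, we can prescribe the vectors $L_0v_1,\dots,L_0v_t$ while taking $v_i\in\ker L_i$ for $1\le i\le m$.

We can now state the main result.

\begin{theorem}\label{main}
Let $\cL=(L_0,\dots,L_m)$ and $\cM=(M_0,\dots,M_{m'})$ be systems on $X$, and suppose that $\cL$ has finite complexity. If $\kk=\F_p$, suppose that $p>\max(m,m')$. Consider the following statements, in which $f:X_G\to\C$ is bounded and $G$ ranges over the admissible groups (for some $N$, if $\kk=\Q$).

(i) $P_t(\cL)\subseteq P_t(\cM)$ for every $t\ge1$.

(ii) There is a constant $C=C(\cL,\cM)$ such that, for $0<\delta\le1/2$, if $\|f\|_\cL\ge\delta$ then $\|f\|_\cM\ge\delta^C$.

(iii) For every $\delta>0$ there exists $\epsilon>0$ such that if $\|f\|_\cL\ge\delta$ then $\|f\|_\cM\ge\epsilon$.

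Then (i) implies (ii). If $\cM$ also has finite complexity, then all three statements are equivalent.
\end{theorem}

When (ii) holds we say that $\cM$ controls $\cL$ \emph{polynomially}.

To avoid naming a great many exponents, we fix $0<\delta\le1/2$ and call a number \emph{large} if its modulus is at least $\delta^{O(1)}$. A set is \emph{dense} if its density is large, and two functions $F$ and $g$ \emph{correlate} if $\E Fg$ is large. The implied constants in a conclusion may depend on those in the hypotheses and on the linear maps involved, but never on $G$ or $\delta$. For a function $u$ and a sign $\varepsilon$, the symbol $u^\varepsilon$ means $u$ if $\varepsilon=1$ and $\overline u$ if $\varepsilon=-1$.

We end this section with some standard facts. A \emph{cylinder function} of $z=(z_1,\dots,z_r)$ is a product of bounded functions, each of which is independent of at least one $z_b$. Recall that the box norm of a function $H(z)$ is defined by
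\[\|H\|_\square^{2^r}=\E_{z^0,z^1}\prod_{\omega\in\{0,1\}^r}H^{(-1)^{|\omega|}}(z_1^{\omega_1},\dots,z_r^{\omega_r}).\]
The Cauchy--Schwarz inequality gives $|\E Hc|\le\|H\|_\square$ for every cylinder function $c$. Conversely, if $H$ is bounded, then fixing $z^1$ suitably gives a cylinder function $c$ with $|\E Hc|\ge\|H\|_\square^{2^r}$. Write $\Sigma z$ for the sum of the coordinates of $z$. The uniformity norm $\|F\|_{U^r}$ is the box norm of $F(\Sigma z)$. Therefore, if $\cD_r$ is the class of functions $x\mapsto\E_{\Sigma z=x}\,c(z)$, with $c$ a cylinder function of $r$ variables, then every bounded $F$ satisfies
\begin{equation}\label{duality}
\|F\|_{U^r}^{2^r}\le\max_{g\in\cD_r}|\E Fg|\le\|F\|_{U^r}.
\end{equation}
Note that $\cD_1$ consists of constants and that $\|F\|_{U^1}=|\E F|$.

\begin{lemma}\label{vn}
If $\cL$ has finite complexity and $f_0,\dots,f_m$ are bounded, then $|\Lambda_\cL(f_0,\dots,f_m)|\le\|f_i\|_{U^m}$ for every $i$.
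\end{lemma}

\begin{proof}
For $j\ne i$ let $S_j:X_i\to\ker L_j$ be a right inverse of $L_i$. Replace $v$ by $v+\sum_{j\ne i}S_jz_j$ and average over $z$. For fixed $v$, the $i$th factor is $f_i(L_iv+\Sigma z)$ and the $j$th is independent of $z_j$.
\end{proof}

Given $f_0,\dots,f_m$, the \emph{dual function at $i$} is
\[D_i(x)=\E_{L_iv=x}\prod_{j\ne i}f_j(L_jv).\]
We have $\Lambda_\cL(f_0,\dots,f_m)=\E f_iD_i$, so we may replace $f_i$ by any function that correlates with $D_i$ and the average will be large. This device is familiar from the work of Peluse \cite{Pe} and Manners \cite{Ma2}. For example, if the average is large to begin with, then so is $\|D_i\|_2$, and we may replace $f_i$ by $\overline{D_i}$. When $\cL$ has finite complexity, Lemma \ref{vn} then shows that $\|D_i\|_{U^m}$ is large, so by \eqref{duality} we may replace $f_i$ by a function in $\cD_m$.

An \emph{$\cM$-dual function} is a dual function at $0$, for the system $\cM$, of some bounded functions. Translates of $\cM$-dual functions are $\cM$-dual functions.

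\begin{lemma}\label{absorb}
If $D$ is an $\cM$-dual function, then $\|fD\|_\cM\le\|f\|_\cM$. Also, $|\E f|\le\|f\|_\cM$.
\end{lemma}

\begin{proof}
If $D$ is formed from $h_1,\dots,h_{m'}$, then $D(M_0w)=\E_{M_0w'=0}\prod_{j\ge1}h_j(M_jw+M_jw')$. For fixed $w'$ the $j$th factor is a bounded function of $M_jw$, and this proves the first statement. For the second, put the constant function $1$ in every other position.
\end{proof}

\section{The comparison theorem for systems of finite complexity}

We write $M_j:W\to X_j'$ for the maps in $\cM$. It is obvious that (ii) implies (iii) in Theorem \ref{main}. We shall begin with the shorter of the two remaining implications.

\subsection{Inclusion of relations is necessary}

In this subsection only, we use two results about polynomials over $\F_p$. The \emph{bias} of an $\F_p$-valued function $R$ is $|\E\,e(R/p)|$, where $e(\alpha)=\exp(2\pi i\alpha)$. The first result is the inverse theorem of Tao and Ziegler \cite{TZ}: if $p\ge r$ and $F:\F_p^n\to\C$ is bounded with $\|F\|_{U^r}\ge\epsilon$, then $|\E\,F\,e(Q/p)|\ge c(p,r,\epsilon)>0$ for some polynomial $Q$ of degree less than $r$. The second is Lovett's theorem \cite{Lo} that the bias of a sum of $t$-linear forms is at least the product of their biases. We also note that restricting one variable of a $t$-linear form to a subspace cannot decrease its bias, since the bias is the probability, over the other variables, that the resulting linear form vanishes identically.

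\begin{theorem}\label{necessary}
If $\cL$ and $\cM$ have finite complexity, then (iii) implies (i) in Theorem \ref{main}.
\end{theorem}

\begin{proof}
Suppose that $B\in P_t(\cL)\setminus P_t(\cM)$. By duality there is a tensor $\tau=\sum_aw_{a,1}\otimes\dots\otimes w_{a,t}$ in $W\ot$ such that $M_j\ot\tau=0$ for $j\ge1$ and $B(M_0\ot\tau)=1$. If $\kk=\Q$, reduce everything modulo a sufficiently large prime $p$.

Let $G=(\F_p^n)^t$, so that an element $x$ of $X_G$ is an array of vectors $x^{b,k}$ with $1\le b\le t$ and $1\le k\le n$. Define
\[P(x)=\sum_{k=1}^nB(x^{1,k},\dots,x^{t,k}).\]
Applying the same formula to the other forms in a relation that contains $B$, we see that $\|e(P/p)\|_\cL=1$. By (iii), $\|e(P/p)\|_\cM$ is bounded below independently of $n$. We now apply the inverse theorem to the dual functions at $1,\dots,m'$ in turn. This gives polynomials $Q_j$ of degree less than $m'$ such that the bias of
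\[R=P\circ M_0+\sum_{j\ge1}Q_j\circ M_j\]
is bounded below independently of $n$.

Suppose that the largest degree $T$ of the $Q_j$ exceeds $t$. Let $\lambda\in\{1,\dots,p-1\}$ be a primitive root modulo $p$, and replace $R(w)$ by
\[\sum_{l=1}^{\lambda^T}R(w+q_l)-R(\lambda w+q_0).\]
Averaging over the shifts $q_l$ shows that for some choice of them the bias is still bounded below. The new polynomial has the same form as $R$. The $Q_j$ now have degree less than $T$, and $P$ has been replaced by a polynomial of degree $t$ whose leading part has been multiplied by $\lambda^T-\lambda^t$. This factor is non-zero because $0<T-t<p-1$. After repeating this we may assume that $R$ has degree at most $t$.

The $t$th additive derivative $\Theta$ of $R$ is then a $t$-linear form with bias $\|e(R/p)\|_{U^t}^{2^t}$, which is bounded below. Let $y_b$ range over the $b$th factor $\F_p^n$ of $G$. By Lovett's theorem, the bias of
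\[\sum_a\Theta(w_{a,1}\otimes y_1,\dots,w_{a,t}\otimes y_t)\]
is bounded below as well. The $Q_j$ contribute nothing to this sum, since $M_j\ot\tau=0$. It is therefore a non-zero multiple of $\sum_ky_{1,k}\cdots y_{t,k}$. But that form has bias $(1-(1-1/p)^{t-1})^n$, which tends to zero.
\end{proof}

\subsection{Frequency maps and their identities}

From now on we fix $t\ge1$, with $t<p$ if $\kk=\F_p$. We write a $t$-tuple $z$ as $(z_1,y)$, where $y=(z_2,\dots,z_t)$. We set $\Delta_hF(x)=F(x+h)\overline{F(x)}$ and $\Delta_y=\Delta_{z_2}\cdots\Delta_{z_t}$. If $F$ is bounded, then $\Delta_yF(z_1)$ is equal to $F(\Sigma z)$ times a cylinder function.

Let $Z$ be a vector space and let $\widehat Z$ be the dual group of $Z_G$, written additively. A \emph{frequency map} on $Z$ is a map $\xi:E\to\widehat Z$, where $E\subseteq Z_G^{t-1}$. A \emph{line} is a subset of $Z_G^{t-1}$ obtained by fixing all coordinates but one. We call $\xi$ a \emph{Freiman map} if its restriction to every line is a Freiman homomorphism of order $3$, and hence also of order $2$. We call it \emph{degenerate} on a set $S$ if it agrees on $S$ with a sum $\phi_2+\dots+\phi_t$, where $\phi_b$ is independent of $z_b$. In that case $1_S(y)e(\xi(y)\cdot z_1)$ is a cylinder function. (When $t=1$, a frequency map is a single character, which is degenerate if it is zero.)

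We shall twice use the following consequence of H\"older's inequality, applied one coordinate at a time. If $E$ has density $\alpha$ and we choose $J$ independent uniform values for each of the $t-1$ coordinates, then
\begin{equation}\label{grid}
\mathbb P(\text{all $J^{t-1}$ points of the resulting grid lie in }E)\ge\alpha^{J^{t-1}}.
\end{equation}

Our first lemma is essentially due to Gowers \cite{G}. The last step of the proof is taken from the treatment of general groups by Green and Tao \cite{GTu3}.

\begin{lemma}\label{freiman}
Let $F:Z_G\to\C$ be bounded, with $\|F\|_{U^{t+1}}$ large. Then there is a Freiman map $\xi$ on a dense set $E$ such that
\begin{equation}\label{coeff}
\E_x\,\Delta_yF(x)\,e(\xi(y)\cdot x)\quad\text{is large for every }y\in E.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|F\|_{U^{t+1}}^{2^{t+1}}=\E_y\|\Delta_yF\|_{U^2}^4$, some frequency map on a dense set satisfies \eqref{coeff}. Both \eqref{coeff} and the Freiman property pass to subsets, so we can treat the $t-1$ directions one after another. Given a direction, discard the lines in that direction on which $E$ has less than half its average density.

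Identify one of the remaining lines with $Z_G$. On it we have $\Delta_yF=\Delta_hg$ for a fixed bounded function $g$, where $h$ is the varying coordinate. Hence there is a bounded function $a$, supported on the points of $E$, such that
\[\E_{x,x'}\,g(x')\overline{g(x)}\,a(x'-x)e(\xi(x'-x)\cdot x)\]
is large. It follows that $a(x'-x)e(\xi(x'-x)\cdot x)$ has large box norm. Expand this norm and average over a simultaneous translation of all four variables. Only the additive quadruples respected by $\xi$ survive, so the graph of $\xi$ on this line contains at least $\delta^{O(1)}|Z_G|^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequalities (see \cite{TV}), it has a subset $\Gamma$ with $|\Gamma|\ge\delta^{O(1)}|Z_G|$ and $|4\Gamma-3\Gamma|\le\delta^{-O(1)}|\Gamma|$.

Let $R=\{\zeta:(0,\zeta)\in3\Gamma-3\Gamma\}$. As $\Gamma$ is a graph, $|R||\Gamma|\le|4\Gamma-3\Gamma|$, so $|R|\le\delta^{-O(1)}$. If $\zeta\ne0$ and $x$ is random, then $\zeta\cdot x$ has distance at least $1/4$ from $\Z$ with probability at least $1/3$. So there are $O(\log(1/\delta))$ points $x_j$ such that every non-zero $\zeta\in R$ has this property at some $x_j$. Pass to a dense subset of $\Gamma$ on which each $\xi(h)\cdot x_j$ lies in a fixed half-open interval of length $1/12$. There, a difference of two sums of three values of $\xi$ cannot be a non-zero element of $R$, so $\xi$ is a Freiman homomorphism of order $3$.
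\end{proof}

A Freiman map may be a union of several unrelated multilinear maps, defined on sets that have no line in common. We shall need to rule this out. Given a set $E^+\subseteq Z_G^{t-1}$, say that $y$ and $y''$ are \emph{joined} if $E^+$ contains all $2^{t-1}$ points that take each coordinate from either $y$ or $y''$. Let $d(y,y')$ be the density of the set of points that are joined to both $y$ and $y'$.

\begin{definition}
A frequency map $\xi$ on a dense set $E$ is \emph{coherent} if it extends to a Freiman map on a set $E^+$ with the following property. For every $0<\eta\le 1$, the set of pairs $(y,y')\in E^2$ with $d(y,y')\le\eta$ has density at most $\delta^{-O(1)}\eta^\gamma$, where $\gamma>0$ is a constant.
\end{definition}

If $\xi_0,\dots,\xi_m$ are coherent maps on spaces $X_0,\dots,X_m$, then $(\xi_0,\dots,\xi_m)$, defined on the product of their domains, is a coherent map on $X_0\oplus\dots\oplus X_m$. Indeed, its function $d$ is the product of theirs, so if $d\le\eta$ then one of the factors is at most $\eta^{1/(m+1)}$.

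The next lemma is an instance of dependent random choice.

\begin{lemma}\label{drc}
A Freiman map on a dense set $E^+$ has a coherent restriction.
\end{lemma}

\begin{proof}
Choose $y''$ at random and let $E$ be the set of points joined to it. By \eqref{grid}, the expected density $\beta$ of $E$ is large, and with probability at least $\beta/2$ the density is at least $\beta/2$. By the definition of $d$, the quantity $\E_{y,y'}1_E(y)1_E(y')/d(y,y')$ has expectation at most $1$, where terms with $d(y,y')=0$ are taken to be zero. So it exceeds $4/\beta$ with probability at most $\beta/4$. For some $y''$, therefore, $E$ is dense and the pairs in $E^2$ with $d\le\eta$ have density at most $4\eta/\beta$.
\end{proof}

We now come to the identities. An \emph{expression} from $Y$ to $Z$ is a finite list of linear maps $A_a:Y\to Z$ and signs $\varepsilon_a$, which we write as $\bA=\sum_a\varepsilon_a[A_a]$. Its \emph{type} is the linear map
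\[\sum_a\varepsilon_aA_a\ot:Y\ot\to Z\ot.\]
A map between $t$th tensor powers is \emph{equivariant} if it commutes with permutations of the factors.

\begin{lemma}\label{types}
Every equivariant map $Y\ot\to Z\ot$ is the type of an expression.
\end{lemma}

\begin{proof}
The equivariant maps are the symmetric tensors in $\mathrm{Hom}(Y,Z)\ot$. Since $t!$ is invertible, polarization shows that these are spanned by the tensors $A\ot$. Over $\F_p$ the coefficients can be taken to be integers. The same is true over $\Q$, because $q^{-1}A\ot=q^{t-1}(A/q)\ot$.
\end{proof}

Let $\xi:E\to\widehat Z$ be a frequency map and let $s=(s_a)$ be a tuple of shifts $s_a\in Z_G^{t-1}$. We define a frequency map on $Y$ by
\[\xi_{\bA,s}(y)=\sum_a\varepsilon_aA_a^*\,\xi(A_ay+s_a),\]
where $A_a$ acts on $y$ coordinatewise and $A_a^*:\widehat Z\to\widehat Y$ is its adjoint. The domain of $\xi_{\bA,s}$ is the set of $y$ such that every $A_ay+s_a$ lies in $E$. If $\xi$ were multilinear and defined everywhere, then modulo degenerate maps $\xi_{\bA,s}$ would depend only on the type of $\bA$. The next two lemmas recover as much of this as we need.

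\begin{lemma}\label{identity}
Let $\xi$ be a Freiman map on a dense set $E$, and let $\bA$ be an expression of type zero. Then there is a random choice of shifts $s$ and a set $S\subseteq Y_G^{t-1}$ such that each $s_a$ is uniformly distributed, $\xi_{\bA,s}$ is defined and degenerate on $S$, and $\mathbb P(y\in S)$ is large for every $y$.
\end{lemma}

\begin{proof}
Tensor products over $\kk$ agree with tensor products over $\Z$. Hence, in the free Abelian group on $\mathrm{Hom}(Y,Z)^t$, the element $\sum_a\varepsilon_a(A_a,\dots,A_a)$ is a finite signed sum of elements of the form
\begin{equation}\label{elementary}
(\dots,B+B',\dots)-(\dots,B,\dots)-(\dots,B',\dots).
\end{equation}
Let $\mathcal B$ be the finite set consisting of the $A_a$ and all the maps that appear in this sum. For $2\le b\le t$ and $B\in\mathcal B$, choose $s_{b,B}\in Z_G$ independently and uniformly. Let $S$ be the set of $y=(z_2,\dots,z_t)$ such that
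\[(B_2z_2+s_{2,B_2},\dots,B_tz_t+s_{t,B_t})\in E\quad\text{for all }B_2,\dots,B_t\in\mathcal B.\]
By \eqref{grid}, each $y$ lies in $S$ with large probability.

To a tuple $(B_1,\dots,B_t)\in\mathcal B^t$ associate the map on $S$ obtained by applying $B_1^*\xi$ to the point just displayed, and extend this additively. If the varying entry in \eqref{elementary} is the first, then the associated map is zero. If it is the $b$th, with $b\ge2$, then the associated map takes equal values at any two points of $S$ that differ only in the coordinate $z_b$. This follows from the Freiman property and the identity
\[(B+B')z_b+Bz_b'+B'z_b'=(B+B')z_b'+Bz_b+B'z_b,\]
since the same three shifts are added to the two sides. Thus the map associated with $\sum_a\varepsilon_a(A_a,\dots,A_a)$ is degenerate on $S$. This map is $\xi_{\bA,s}$, where $s_a=(s_{2,A_a},\dots,s_{t,A_a})$.
\end{proof}

In Lemma \ref{identity} we were free to choose the shifts and the set $S$. For coherent maps we can work inside any dense set that is given to us, and we can also use an identity that is already known. Call an expression $\bK$ \emph{null} for $\xi$ if, for a dense set of tuples $s$, the map $\xi_{\bK,s}$ is defined and degenerate on a dense set.

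\begin{lemma}\label{robust}
Let $\xi:E\to\widehat Z$ be coherent. Let $\bK=\sum_i[K_i]$ be a null expression from $V$ to $Z$, of type $\theta$. Let $\bA$ be an expression from $Y$ to $Z$ of type $\theta\rho$, where $\rho:Y\ot\to V\ot$ is equivariant. Let $\Omega$ be a dense set of pairs $(s,y)$ for which $\xi_{\bA,s}(y)$ is defined. Then there exists $s$ such that $\xi_{\bA,s}$ is degenerate on a dense set of $y$ with $(s,y)\in\Omega$.
\end{lemma}

\begin{proof}
Choose an expression $\sum_j\varepsilon_j'[C_j]$ of type $\rho$. Then
\[\bA'=\bA-\sum_{i,j}\varepsilon_j'[K_iC_j]\]
has type zero. We write $A_a'$ for the maps in $\bA'$. Since $\bK$ is null, there is a dense set $\Omega'$ of pairs $(s',y')$ such that $\xi_{\bK,s'}$ is defined and degenerate on the fibre of $\Omega'$ over each $s'$. We shall make three rounds of independent random choices.

First choose uniformly $s$ and $y$, and for each $j$ a tuple $s^j$ of shifts for $\bK$ and a point $v^j\in V_G^{t-1}$. With large probability,
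\begin{equation}\label{event1}
(s,y)\in\Omega\quad\text{and}\quad(s^j,C_jy+v^j)\in\Omega'\text{ for every }j.
\end{equation}
Let $r$ be the tuple of shifts for $\bA'$ that agrees with $s$ on the terms of $\bA$ and gives the term $[K_iC_j]$ the shift $K_iv^j+s^j_i$. When \eqref{event1} holds, we have
\begin{equation}\label{difference}
\xi_{\bA,s}(y)-\xi_{\bA',r}(y)=\sum_j\varepsilon_j'C_j^*\,\xi_{\bK,s^j}(C_jy+v^j).
\end{equation}

Next, choose shifts $r'$ and a set $S$ by applying Lemma \ref{identity} to $\bA'$. With large probability, \eqref{event1} holds and $y\in S$. In that case $A_a'y+r_a$ and $A_a'y+r_a'$ belong to $E$ for every $a$. Each of these pairs of points is uniformly distributed before we condition on anything. So by coherence there is a large $\eta$ such that we lose at most half of our event if we also demand that $d(A_a'y+r_a,A_a'y+r_a')>\eta$ for every $a$.

Finally, choose a tuple $r''$ of shifts for $\bA'$ uniformly. Conditional on the events so far, there is a large probability that $A_a'y+r_a''$ is joined to both $A_a'y+r_a$ and $A_a'y+r_a'$ for every $a$.

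Now fix all the choices apart from $y$, in such a way that all these events hold for a dense set $T$ of values of $y$. The right-hand side of \eqref{difference} is degenerate on $T$, and so is $\xi_{\bA',r'}$. It is therefore enough to show that each $\xi(A_a'y+r_a)-\xi(A_a'y+r_a')$ is degenerate on $T$. Change the shift from $r_a$ to $r_a''$, and then to $r_a'$, one coordinate at a time. Every intermediate point lies in $E^+$. When the coordinate with index $b$ is changed, the resulting difference of values of $\xi$ is independent of $z_b$ on $T$, because $\xi$ is a Freiman homomorphism of order $2$ on each line of $E^+$. This proves the lemma.
\end{proof}

\subsection{Inclusion of relations is sufficient}

We must now convert statements about frequency maps into statements about functions. Given $\xi:E\to\widehat Z$, let $\cP(\xi)$ be the class of functions on $Z_G$ of the form
\[u(x)=\E_{\Sigma z=x}\,1_E(y)\,e(\xi(y)\cdot z_1)\,c(z),\]
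where $c$ is a cylinder function of $t$ variables. These will be our substitutes for polynomial phases of degree $t$ with a prescribed leading part. A tensor product of functions in the classes $\cP(\xi_i)$ belongs to the class of the product map.

\begin{lemma}\label{purify}
If $F$ is bounded and $\|F\|_{U^{t+1}}$ is large, then $F$ correlates with a function in $\cP(\xi)$ for some coherent $\xi$.
\end{lemma}

\begin{proof}
Lemmas \ref{freiman} and \ref{drc} give a coherent $\xi$ that satisfies \eqref{coeff}. Multiply the averages in \eqref{coeff} by phases depending on $y$ to make them positive, average over $y$, and recall that $\Delta_yF(z_1)$ is $F(\Sigma z)$ times a cylinder function.
\end{proof}

Let $\bA=\sum_a\varepsilon_a[A_a]$ be an expression from $Y$ to $Z$. A \emph{monomial} in $u$ of \emph{shape} $\bA$ is a function on $Y_G$ of the form
\[x\mapsto\prod_au^{\varepsilon_a}(A_ax+q_a),\]
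where the $q_a$ are arbitrary elements of $Z_G$. Its \emph{type} is the type of $\bA$. Types add when monomials are multiplied, and they are unchanged by translation.

\begin{lemma}\label{monomials}
Let $u\in\cP(\xi)$, and let $F$ be a bounded function that correlates with a monomial in $u$ of shape $\bA$.

(i) The norm $\|F\|_{U^{t+1}}$ is large.

(ii) If $F=1$, then $\bA$ is null for $\xi$.

(iii) If $\xi$, $\bK$ and $\bA$ are as in Lemma \ref{robust}, then $\|F\|_{U^t}$ is large.
\end{lemma}

\begin{proof}
Let $H(z)=1_E(y)e(\xi(y)\cdot z_1)c(z)$, so that $u(x)=\E_{s}H(x-\Sigma s,s)$, where $s$ ranges over $Z_G^{t-1}$. Expand the $a$th factor of the monomial in this way, with a variable $s_a$. Then replace $x$ by $x+\Sigma z$ and $s_a$ by $s_a+A_ay$, and average over $z=(z_1,y)\in Y_G^t$. We find that
\[\E_{x,s}\,\E_z\,F(x+\Sigma z)\prod_aH^{\varepsilon_a}\bigl(A_az_1+A_ax+q_a-\Sigma s_a,\ A_ay+s_a\bigr)\]
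is large. For fixed $x$ and $s$, the product vanishes unless $\xi_{\bA,s}(y)$ is defined, and it equals $e(\xi_{\bA,s}(y)\cdot z_1)$ times a cylinder function of $z$. Hence there are points $x_s$, cylinder functions $c_s$ and a dense set $\Omega$ such that, for every $(s,y)\in\Omega$, the value $\xi_{\bA,s}(y)$ is defined and
\[\E_{z_1}\,F(x_s+\Sigma z)\,e(\xi_{\bA,s}(y)\cdot z_1)\,c_s(z)\]
is large. A phase depending on $y$ can be absorbed into $c_s$. Therefore,
\begin{equation}\label{carries}
\bigl\|F(x_s+\Sigma z)\,1_S(y)\,e(\xi_{\bA,s}(y)\cdot z_1)\bigr\|_\square\text{ is large}
\end{equation}
whenever $S$ is a dense set contained in the fibre $\Omega_s$. Note that $\Omega_s$ is dense for a dense set of $s$.

By \eqref{carries}, $F(x_s+\Sigma z)$ correlates with $1_S(y)e(\xi_{\bA,s}(y)\cdot z_1)$ times a cylinder function. If we write $z_1=z_1'+z_1''$, then this product becomes a cylinder function of $t+1$ variables. That proves (i).

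For (ii), take $S=\Omega_s$. When $F=1$, the $2^t$th power of the norm in \eqref{carries} is the probability, for random $y^0$ and $y^1$, that all the mixed points $y^\omega$ lie in $S$ and
\[\sum_{\omega\in\{0,1\}^{t-1}}(-1)^{|\omega|}\xi_{\bA,s}(y^\omega)=0.\]
Fix $y^0$ so that this holds for a dense set of $y^1$. Every term apart from $\xi_{\bA,s}(y^1)$ is independent of some coordinate of $y^1$, so $\xi_{\bA,s}$ is degenerate on that set.

For (iii), Lemma \ref{robust} allows us to choose $s$ and $S$ so that $\xi_{\bA,s}$ is degenerate on $S$. Then $1_S(y)e(\xi_{\bA,s}(y)\cdot z_1)$ is a cylinder function of $t$ variables. So $F(x_s+\Sigma z)$ correlates with such a function, and $\|F\|_{U^t}$ is large.
\end{proof}

The next lemma constructs approximate solutions of an arbitrary linear functional equation. An obvious choice of functions solves the equation up to an error of degree less than $t$. We remove the error by differencing $t$ times in directions that themselves depend on the variable. This is the analogue of passing from a polynomial to its leading part.

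\begin{lemma}\label{model}
Let $u:Z_G\to\C$ be bounded, with $\|u\|_{U^{t+1}}$ large. Let $N_j:U\to Y_j$ be finitely many linear maps and let $\rho_j:Y_j\ot\to Z\ot$ be equivariant maps such that $\sum_j\rho_jN_j\ot=0$. Then there are monomials $g_j$ in $u$, of types $\rho_j$ and with shapes that depend only on the $\rho_j$, such that $\E_{x\in U_G}\prod_jg_j(N_jx)$ is large.
\end{lemma}

\begin{proof}
For each $j$ choose an expression of type $\rho_j/t!$, and compose its maps with $N_j$. Taken together, these form an expression $\bA$ from $U$ to $Z$ of type zero. Let $\zeta$ be the Freiman map that Lemma \ref{freiman} provides for $u$. By Lemma \ref{identity} there are shifts $s$ and a dense set $S$ on which $\zeta_{\bA,s}$ is defined and degenerate. For $y\in S$ and $q=(q_a)$, put $y_a=A_ay+s_a$ and
\[\Psi_q(y)=\E_{z_1}\prod_a\Bigl(\Delta_{y_a}u(A_az_1+q_a)\,e\bigl(\zeta(y_a)\cdot(A_az_1+q_a)\bigr)\Bigr)^{\varepsilon_a}.\]
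The average of $\Psi_q(y)$ over $q$ is a product of the quantities in \eqref{coeff} and their conjugates, so it is large. We can therefore fix $q$ so that $\E_y1_S(y)|\Psi_q(y)|$ is large.

Let $F(x)=\prod_au^{\varepsilon_a}(A_ax+q_a+\Sigma s_a)$. For $y\in S$, the product in the definition of $\Psi_q(y)$ is equal to $F(\Sigma z)e(\zeta_{\bA,s}(y)\cdot z_1)$ times a cylinder function. Since $\zeta_{\bA,s}$ is degenerate on $S$, it follows that $\|F\|_{U^t}$ is large. By construction $F=\prod_jg_j^0\circ N_j$, where $g_j^0$ is a monomial of type $\rho_j/t!$.

In the usual formula for the $U^t$-norm, add the same variable $x$ to each of the $t$ differences. This gives
\[\|F\|_{U^t}^{2^t}=\E_{h_0,h}\,\E_x\prod_{\omega\in\{0,1\}^t}F^{(-1)^{t-|\omega|}}\bigl(|\omega|x+h_0+\omega\cdot h\bigr).\]
Fix $h_0$ and $h=(h_1,\dots,h_t)$ so that the inner average is large, and define
\[g_j(x)=\prod_{\omega}(g_j^0)^{(-1)^{t-|\omega|}}\bigl(|\omega|x+N_j(h_0+\omega\cdot h)\bigr).\]
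The inner average is then $\E_x\prod_jg_j(N_jx)$. The type of $g_j$ is $\rho_j$, because $\sum_\omega(-1)^{t-|\omega|}|\omega|^t=t!$.
\end{proof}

We are now ready for the inductive step.

\begin{proposition}\label{step}
Suppose that $P_t(\cL)\subseteq P_t(\cM)$. Let $f_0$ be bounded, let $f_1,\dots,f_m\in\cD_{t+1}$, and suppose that $\Lambda_\cL(f_0,f_1,\dots,f_m)$ is large. Then there are an $\cM$-dual function $D$ and functions $f_1',\dots,f_m'\in\cD_t$ such that $\Lambda_\cL(f_0D,f_1',\dots,f_m')$ is large.
\end{proposition}

\begin{proof}
Take $i=1,\dots,m$ in turn. The current dual function at $i$ correlates with $f_i$, so it has large $U^{t+1}$-norm by \eqref{duality}. By Lemma \ref{purify} we may replace $f_i$ by some $u_i\in\cP(\xi_i)$, with $\xi_i$ coherent. Thus
\begin{equation}\label{first}
\Lambda_\cL(f_0,u_1,\dots,u_m)\text{ is large.}
\end{equation}
Let $D_0$ be the dual function at $0$ in this average. Then $\overline{D_0}\circ L_0$ correlates with $\prod_{i\ge1}u_i\circ L_i$, which is a monomial with one factor in $u_1\otimes\dots\otimes u_m$. By Lemma \ref{monomials}(i), $\|D_0\|_{U^{t+1}}=\|\overline{D_0}\circ L_0\|_{U^{t+1}}$ is large. So there is also a function $u_0\in\cP(\xi_0)$, with $\xi_0$ coherent, such that $\Lambda_\cL(u_0,u_1,\dots,u_m)$ is large.

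Let $Z=X_0\oplus\dots\oplus X_m$, with inclusions $\iota_i:X_i\to Z$. The function $u=u_0\otimes\dots\otimes u_m$ lies in $\cP(\xi)$, where $\xi=(\xi_0,\dots,\xi_m)$ is coherent. Each $\|u_i\|_2$ is large, so $\overline u$ correlates with $u$, and $\|u\|_{U^{t+1}}$ is large by Lemma \ref{monomials}(i). If we fix all the arguments of $u$ except the $i$th, at points where the corresponding factors are large, then we see that $\kappa_iu_i$ is a monomial in $u$ of shape $[\iota_i]$ for some large constant $\kappa_i$. Hence a monomial of shape $\bK=\sum_{i=0}^m[\iota_iL_i]$ has large average. By Lemma \ref{monomials}(ii), $\bK$ is null for $\xi$. Let $\theta$ be its type.

We now need some linear algebra. Since $t!$ is invertible, there is an equivariant projection $\Pi$ on $Z\ot$ whose kernel is the image of $\theta$. Put $\pi_i=\Pi\iota_i\ot$. Then
\[\sum_{i=0}^m\pi_iL_i\ot=\Pi\theta=0.\]
Thus each coordinate of $\pi_0$ is a $t$-linear form in $P_t(\cL)$, and therefore in $P_t(\cM)$. This means that there are linear maps $\sigma_j:(X_j')\ot\to Z\ot$ such that
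\[\pi_0M_0\ot+\sum_{j=1}^{m'}\sigma_jM_j\ot=0.\]
Also, the image of $\iota_i\ot-\pi_i$ lies in that of $\theta$, so $\iota_i\ot-\pi_i=\theta\rho_i$ for some linear map $\rho_i$. By averaging over permutations we may take the $\sigma_j$ and the $\rho_i$ to be equivariant.

Let $U=\{(v,w)\in V\oplus W:L_0v=M_0w\}$, and regard the $L_i$ and $M_j$ as maps on $U$. Since $L_0=M_0$ on $U$, subtracting the last two displayed equations gives
\[\sum_{i\ge1}(-\pi_i)L_i\ot+\sum_{j\ge1}\sigma_jM_j\ot=0.\]
By Lemma \ref{model} there are monomials $g_i$ and $h_j$ in $u$, of types $-\pi_i$ and $\sigma_j$, such that
\[\E_{L_0v=M_0w}\prod_{i\ge1}g_i(L_iv)\prod_{j\ge1}h_j(M_jw)\]
is large. This average is $\Lambda_\cL(D,g_1,\dots,g_m)$, where $D$ is the $\cM$-dual function formed from the $h_j$.

Translate $D,g_1,\dots,g_m$ by $L_0v',\dots,L_mv'$ respectively, for a random $v'\in V_G$. The expected value of $\Lambda_\cL(f_0D,u_1g_1,\dots,u_mg_m)$ is then the product of $\Lambda_\cL(D,g_1,\dots,g_m)$ and the average in \eqref{first}. We may therefore fix $v'$ so that
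\[\Lambda_\cL(f_0D,u_1g_1,\dots,u_mg_m)\text{ is large.}\]
Now $\kappa_iu_ig_i$ is a monomial in $u$ of type $\iota_i\ot-\pi_i=\theta\rho_i$. Take $i=1,\dots,m$ in turn once more. The current dual function at $i$ correlates with this monomial, so it has large $U^t$-norm by Lemma \ref{monomials}(iii). By \eqref{duality} we may replace $u_ig_i$ by a function $f_i'\in\cD_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Theorem \ref{necessary}, it remains to show that (i) implies (ii). Suppose that $\|f\|_\cL\ge\delta$. As we saw after Lemma \ref{vn}, there are functions $f_1,\dots,f_m\in\cD_m$ such that $\Lambda_\cL(f,f_1,\dots,f_m)$ is large. Apply Proposition \ref{step} with $t=m-1,m-2,\dots,1$. At the end, the functions in positions $1,\dots,m$ belong to $\cD_1$, so they are constants. Hence $\E fD^{(1)}\cdots D^{(m-1)}$ is large, where the $D^{(t)}$ are $\cM$-dual functions. By Lemma \ref{absorb}, $\|f\|_\cM$ is large. All the expressions used along the way were determined by $\cL$ and $\cM$, so the same is true of the final exponent and of $N$.
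\end{proof}

Let us now deduce the two consequences described in the introduction.

\begin{corollary}\label{gowers}
Let $\cL=(L_0,\dots,L_m)$ have finite complexity, with $p>m$ if $\kk=\F_p$, and let $0\le s<m$. The $U^{s+1}$-norm controls $\|\cdot\|_\cL$ if and only if $P_{s+1}(\cL)=0$. It is controlled by $\|\cdot\|_\cL$ if and only if $P_t(\cL)$ contains every $t$-linear form for $1\le t\le s$. In both cases the control is polynomial.

In particular, suppose that the $L_i$ are pairwise independent linear forms, and let $s\ge0$ be maximal such that $L_0^{\otimes s}$ lies in the span of the other $L_i^{\otimes s}$. Then $\|\cdot\|_\cL$ and $\|\cdot\|_{U^{s+1}}$ control each other polynomially.
\end{corollary}

\begin{proof}
Let $\mathcal A$ be the system $(x+jd)_{0\le j\le s+1}$, with $x,d\in X$. Then
\[\|f\|_{U^{s+1}}^{2^{s+1}}\le\|f\|_{\mathcal A}\le\|f\|_{U^{s+1}}.\]
The second inequality is Lemma \ref{vn}. For the first, add $d$ to each of the differences in the formula for the norm, and then fix those differences. We know that $P_t(\mathcal A)=0$ for $t>s$. For $t\le s$ and any $t$-linear form $B$, the forms $(-1)^j\binom{s+1}{j}B$ give a relation, so $P_t(\mathcal A)$ contains every form. Now apply Theorem \ref{main} to $\cL$ and $\mathcal A$ in both orders. Here we use the fact that fixing an argument maps $P_t(\cL)$ into $P_{t-1}(\cL)$, so that if one of these spaces is zero then so are all the later ones.
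\end{proof}

\begin{corollary}\label{fields}
Let $K$ be a number field, regarded as a vector space over $\Q$. For a quadruple $a=(a_0,\dots,a_3)$ of distinct elements of $K$, with cross-ratio $\lambda_a$, let $\cL_a$ be the system $(x+a_id)_{0\le i\le3}$ on $K$. Then $\cL_b$ controls $\cL_a$ if and only if $\lambda_b\in\Q(\lambda_a)$, and in that case the control is polynomial.
\end{corollary}

\begin{proof}
These systems have finite complexity, $P_1$ contains every linear form, and $P_t=0$ for $t\ge3$. To compute $P_2$, extend scalars to $\C$. The bilinear forms on $K$ then have a basis consisting of the products $\sigma\otimes\sigma'$ of two embeddings of $K$ into $\C$. The pullbacks of different basis elements involve different pairs of complex coordinates on $K^2$, so a relation splits into one for each pair $(\sigma,\sigma')$. That relation is a linear dependence between the four vectors $(1,\sigma a_i)\otimes(1,\sigma'a_i)$.

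Any three of these vectors are independent, so a non-trivial dependence involves all four. One exists precisely when some non-zero bilinear form on $\C^2$ vanishes at all four pairs. Such a form cannot be a product of two linear forms, so it defines a M\"obius map that takes each $\sigma a_i$ to $\sigma'a_i$. Conversely, such a map gives such a form. Therefore $P_2(\cL_a)\otimes\C$ is spanned by those $\sigma\otimes\sigma'$ for which $\sigma\lambda_a=\sigma'\lambda_a$. So $P_2(\cL_a)\subseteq P_2(\cL_b)$ if and only if any two embeddings that agree at $\lambda_a$ also agree at $\lambda_b$. By Galois theory this is equivalent to $\lambda_b\in\Q(\lambda_a)$.
\end{proof}

When $K=\Q(i)$, the cross-ratio is rational exactly when the four points lie on a circle or a line. This explains the example in the introduction.

\section{Concluding remarks}

Theorem \ref{main} can be restated as a decomposition theorem. If (i) holds and $0<\epsilon\le1/2$, then every $\cL$-dual function $D$ is within $\epsilon$ in $L_1$ of $\epsilon^{-C}$ times a convex combination of $\cM$-dual functions. For otherwise the Hahn--Banach theorem would give a bounded $f$ with $\mathrm{Re}\,\E fD>\epsilon+\epsilon^{-C}\|f\|_\cM$. We would then have $\|f\|_\cL>\epsilon$ and $\|f\|_\cM<\epsilon^C$, contrary to (ii). In the language of ergodic theory, the spaces $P_t(\cL)$ determine the minimal characteristic factor in position $0$, and they do so with polynomial bounds.

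We have made no attempt to estimate the exponent $C$. Some dependence on the coefficients is unavoidable, even for six forms in three variables \cite{Ma1}. Our proof also uses Fourier analysis and sumset estimates, so we do not claim to have settled the versions of the conjectures in \cite{Ma2} that ask for a proof by the Cauchy--Schwarz inequality alone.

Two cases are not covered by our argument. The first is that of small primes. We divided by $t!$ in Lemmas \ref{types} and \ref{model} and when averaging over permutations, and without this division our method does not recover a function from its multilinear leading part.

The second is the case where $\cL$ has infinite complexity, as happens for axis-parallel squares in $G^2$. Two positions can then share a completely arbitrary function of a common variable. An extension of Theorem \ref{main} to such systems would have to take a function with large box norm along $(1,0)$, $(0,1)$ and $(1,-1)$, and separate off factors depending on $x$, on $y$ and on $x+y$, at polynomial cost. Even the qualitative inverse theorem for that norm is very recent (see \cite{Zi}). It would be very interesting to know whether inclusion of relations gives polynomial control for all systems.

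\end{document}
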